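\documentclass[10pt,leqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newcommand{\definition}{\medskip\noindent{\it Definition.\quad}}
\newcommand{\T}{\mathbb T}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cR}{\mathcal R}
\newcommand{\cF}{\mathcal F}
\newcommand{\cN}{\mathcal N}
\newcommand{\w}{\omega}
\newcommand{\ve}{\varepsilon}
\newcommand{\ka}{\kappa}
\newcommand{\nt}[1]{\|#1\|_{\T}}
\DeclareMathOperator{\mes}{mes}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\tr}{tr}
\renewcommand{\thepart}{\Roman{part}}

\begin{document}

\title[Positive Lyapunov exponent for smooth potentials]{Sharp conditions for positive Lyapunov exponent of smooth quasi-periodic Schr\"odinger equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

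\begin{abstract}
We consider the equation
$$-\varphi(n+1)-\varphi(n-1)+\lambda V(x+n\w)\varphi(n)=E\varphi(n),\qquad n\in\Z .$$
Suppose that $V\in C^m$ takes no value more than $m$ times, counting multiplicity, and that $\|n\w\|$ decays at most exponentially. We prove that for large $\lambda$ the Lyapunov exponent equals $\int\log|\lambda V-E|\,dx+O(\lambda^{-c})$ at every energy. This covers every smooth Morse potential, with no variation of the potential. Neither the number of derivatives nor the condition on $\w$ can be relaxed. We also prove that a typical smooth variation of any continuous potential has Lyapunov exponent at least $\log\lambda-O(1)$ at every energy.
\end{abstract}
\maketitle

\section{Introduction}

Let $V$ be a real continuous function on $\T=\R/\Z$. This paper concerns the equation
\begin{equation}\label{eq}
-\varphi(n+1)-\varphi(n-1)+\lambda V(x+n\w)\varphi(n)=E\varphi(n),\qquad n\in\Z,
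\end{equation}
with irrational $\w$ and large $\lambda>0$. Its solutions are propagated by the monodromy matrices
$$
M_{[a,b]}(x)=\prod_{n=b}^{a}\begin{pmatrix}\lambda V(x+n\w)-E&-1\\1&0\end{pmatrix}
=\begin{pmatrix}f_{[a,b]}&-f_{[a+1,b]}\\ f_{[a,b-1]}&-f_{[a+1,b-1]}\end{pmatrix},
$$
where $f_{[a,b]}$ is the Dirichlet determinant of \eqref{eq} on $[a,b]$. The Lyapunov exponent is
$$
L(\lambda V,\w,E)=\lim_{n\to\infty}\frac1n\int_\T\log\|M_{[1,n]}(x)\|\,dx .
$$
The limit is also an infimum, so $L$ is upper semicontinuous in the potential and the energy.

For nonconstant analytic $V$, Sorets and Spencer \cite{SoSp} proved that $L\gtrsim\log\lambda$ at all energies; see Han and Marx \cite{HM} for the asymptotics. Klein \cite{Kl}, after related work of Eliasson \cite{El}, obtained the lower bound for Gevrey potentials without flat points and strongly Diophantine $\w$. Wang and Zhang \cite{WZ} proved $L>(1-o(1))\log\lambda$ for Diophantine $\w$ and $C^2$ Morse potentials with exactly two critical points. Liang, Wang and You \cite{LWY} treated the same potentials for a class of Liouville frequencies.

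For general Morse potentials, the results we know of exclude parameters. Bjerkl\"ov \cite{Bj} obtains, for each energy, a set of frequencies of positive measure which depends on that energy. Chan \cite[Theorem 1.2]{Ch} starts from a $C^3$ Morse function, adds a typical infinite sum of small variations, removes a set of frequencies of measure $\lambda^{-\beta}$ depending on the new potential, and obtains $L\ge\frac14\log\lambda$ for all $E$. Our main result needs no variation, and its set of frequencies is explicit.

\definition A function $V\in C^m(\T)$ is \emph{$m$-valent} if, for every $s\in\R$, the function $V-s$ has at most $m$ zeros counted with multiplicity. A zero at which the first $m$ derivatives vanish counts $m+1$ times.
\medskip

By Rolle's theorem, a $C^m$ Morse function with at most $m$ critical points is $m$-valent. Likewise, every $C^\infty$ function without flat points is $m$-valent for some $m$. Write $\nt{x}=\dist(x,\Z)$.

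\begin{theorem}\label{main}
For each $m\ge2$ there are $b,c>0$ with the following property. Let $V$ be $m$-valent, let $\lambda\ge\lambda_0(V)$, and suppose that
\begin{equation}\label{freq}
\nt{n\w}\ge\lambda^{-bn}\qquad\text{for all }n\ge1 .
\end{equation}
Then for every $E\in\R$
$$
\Bigl|L(\lambda V,\w,E)-\int_\T\log|\lambda V(x)-E|\,dx\Bigr|\le\lambda^{-c}.
$$
In particular $L(\lambda V,\w,E)\ge\log\lambda-C(V)$ for every $E$.
\end{theorem}

Condition \eqref{freq} fails on a set of measure at most $4\lambda^{-b}$. A fixed irrational $\w$ satisfies it for all large $\lambda$ exactly when
$$\beta(\w):=\limsup_{n\to\infty}\frac1n\log\frac1{\nt{n\w}}<\infty .$$

If variations are allowed, then nothing beyond continuity is needed of $V$, and nothing beyond irrationality of $\w$.

\definition Fix $0\le\phi\in C_c^\infty(-1,1)$ with $\sum_j\phi(x-j)=1$. Fix integers $2\le T_1<T_2<\cdots$ and numbers $1\ge\delta_1\ge\delta_2\ge\cdots>0$ such that
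\begin{equation}\label{scales}
\sum_\ell\delta_\ell<\infty,\qquad\sum_\ell\frac1{T_\ell}\log\frac{T_{\ell+1}}{\delta_{\ell+1}}<\infty .
\end{equation}
A \emph{random variation} is the function
$$W(x)=\sum_{\ell\ge1}\delta_\ell\sum_{j\in\Z}t_{\ell,\,j\bmod T_\ell}\,\phi(T_\ell x-j),$$
where the $t_{\ell,j}$ are independent and uniformly distributed in $[-1,1]$.
\medskip

The scales $\log T_{\ell+1}\asymp T_\ell^\alpha$ of \cite{Ch} are allowed, say with $\delta_\ell=T_\ell^{-6}$. Our bumps overlap, whereas those of \cite{Ch} do not, and they carry no linear or quadratic terms. The choice $T_\ell=2^\ell$, $\delta_\ell=\delta e^{-\sqrt{T_\ell}}$ makes $W$ arbitrarily small in $C^\infty$.

\begin{theorem}\label{typ}
Let $V\in C(\T)$ and let $W$ be a random variation. There is a constant $C$ such that for every irrational $\w$, every $\lambda\ge1$ and every $0<\theta<1$,
$$
\mathbb P\bigl\{L(\lambda(V+W),\w,E)\ge\log(\theta\lambda)-C\ \text{ for all }E\in\R\bigr\}\ge1-\theta .
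$$
\end{theorem}

To compare with \cite{Ch}, take $\theta=\lambda^{-1/2}$ and apply Fubini's theorem. With probability at least $1-\lambda^{-1/4}$, the bound $L\ge\frac12\log\lambda-C$ then holds for all $E$ and all $\w$ outside a set of measure $\lambda^{-1/4}$.

The next two theorems show that Theorem \ref{main} is sharp in both hypotheses. For real $r\ge1$, let $C^r$ be the closure of $C^\infty(\T)$ in the $C^r$ norm. Let $\mathcal U_r\subset C^r$ be the open set of functions that have a regular value with more than $r$ preimages.

\begin{theorem}\label{rough}
Let $\w$ be irrational and $r\ge1$. For every $\lambda_1$, the potentials $V$ such that $L(\lambda V,\w,E)=0$ for some $\lambda>\lambda_1$ and some $E$ are dense in $\mathcal U_r$. For $V$ in a dense $G_\delta$ subset of $\mathcal U_r$,
$$\liminf_{\lambda\to\infty}\ \inf_E L(\lambda V,\w,E)=0 .$$
\end{theorem}

\begin{theorem}\label{liou}
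Suppose that $\beta(\w)=\infty$. For $V$ in a dense $G_\delta$ subset of $C^\infty(\T)$ and every rational $\lambda>0$, the Lyapunov exponent of \eqref{eq} vanishes at the bottom of the spectrum.
\end{theorem}

Thus, for even $m\ge2$, real $r\ge2$ and irrational $\w$, the assertion
\begin{quote}
every $C^r$ Morse potential with $m$ critical points satisfies $\inf_EL\ge\frac14\log\lambda$ for all large $\lambda$
\end{quote}
holds if and only if $r\ge m$ and $\beta(\w)<\infty$. For necessity, apply the last two theorems near $\cos\pi mx$. The earlier smooth examples with zero exponent, due to Wang and You \cite{WY}, rely on degenerate potentials.

The generic set in Theorem \ref{rough} depends on $\w$. We do not decide whether a given $C^3$ Morse potential with four or more critical points satisfies the lower bound for \emph{most} $\w$ without variation.

Two difficulties arise in the proof of Theorem \ref{main}. The first is that multiple resonances cannot be eliminated, since there is no free parameter. We show instead that, at every scale, the normalized monodromy matrix has at most $m$ approximate zeros modulo the shift by $\w$. For analytic potentials, such counts are made by complex analysis in Bourgain \cite{Bo}, Goldstein and Schlag \cite{GS2}, and Cao, Shi and Zhang \cite{CSZ}. The last paper also chooses scales by the pigeonhole principle, as we do. Here zeros are counted by divided differences, and excluding $m+1$ of them takes exactly $m$ derivatives.

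The second difficulty is to keep the growth rate from deteriorating when $\beta(\w)>0$. We recover it afresh at each scale by a stopping time argument.

Part I contains the positive results. Section 2 sets up the inductive hypothesis, Section 3 proves the growth estimate, and Section 4 carries out the induction. Theorem \ref{main} is proved in Section 5 and Theorem \ref{typ} in Section 6. Part II contains the proofs of Theorems \ref{rough} and \ref{liou}. Elementary lemmas are collected in the appendices.

\part{}

\section{Resonant phases}

In Sections 2--4, $V$ is $m$-valent, $\w$ satisfies \eqref{freq}, and $|E|\le\lambda(1+\max|V|)$. Implicit constants depend only on $V$ and $m$, and $\lambda$ is large in terms of these. Vectors, matrices and tensors carry the Euclidean (Hilbert--Schmidt) norm. Put
$$
\ve=\frac1{C_0\lambda},\qquad v=\ve(\lambda V-E),\qquad A=\begin{pmatrix}v&-\ve\\ \ve&0\end{pmatrix},\qquad A_I=\ve^{|I|}M_I ,
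$$
where $I$ is an interval of $|I|\ge1$ integers. Choose $C_0=C_0(V)\ge1$ so that $\|A\|_{C^m}:=\sum_{j\le m}\max\|A^{(j)}\|/j!\le1$. This norm is submultiplicative, so
\begin{equation}\label{basic}
\|A_I\|_{C^m}\le1,\qquad\det A_I=\ve^{2|I|},\qquad\ve^{|I|}\le\|A_I(x)\|\le1 .
\end{equation}
Also $\nt{n\w}\ge\ve^{b|n|}$ for $n\ne0$.

A \emph{list} $X$ is a family of at most $m+1$ points of $\T$, with repetitions allowed. We write $|F|_X$ for the largest norm of a divided difference of $F$ at points of $X$; see Appendix A. Smallness of $|F|_X$ means that $F$ nearly vanishes on $X$, with multiplicity. By \eqref{basic} and \eqref{leib},
\begin{equation}\label{mono}
\|A_J(x)\|\le\|A_I(x)\|,\qquad|A_J|_X\lesssim|A_I|_X\lesssim1\qquad\text{for }I\subset J .
\end{equation}

We fix the following constants, which depend only on $m$:
\begin{gather*}
p=m(m+1)+2,\qquad\sigma=(2p)^{-m-1},\qquad\Gamma=5m+3,\qquad D=\Gamma^{(m+1)^2},\\
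K=\frac{24D(3D)^p}{\sigma},\qquad\ka=\frac1{20K},\qquad a=\frac{\ka^2}{(4K)^{m+3}},\qquad b=\frac a{100K}.
\end{gather*}
Let $\Lambda_\ell=[-\ell,\ell]$. Put $\tau_1=\ka^2$, and $\tau_\ell=\ka\ell$ for $\ell\ge2$.

\definition A list $X$ is \emph{$(N,\delta)$-nonresonant} if $\nt{x-y-n\w}\ge\delta$ for all $x,y\in X$ and $0<|n|\le N$.
\medskip

The points of such a list may be arbitrarily close to each other. The following proposition will be proved by induction in Section 4.

\begin{prop}\label{key}
For every $\ell\ge1$ the following holds.

\smallskip\noindent
$(P_\ell)$\quad If $X$ is a $(3\ell,\ve^{a\ell})$-nonresonant list of $m+1$ points, then $|A_{\Lambda_\ell}|_X>\ve^{\tau_\ell}$.
\end{prop}

Define the set of \emph{resonant phases} at scale $\ell$ by
$$\cR_\ell=\{x\in\T:\ \|A_{\Lambda_\ell}(x)\|\le\ve^{2\tau_\ell}\}.$$

\begin{lemma}\label{cover}
Assume $(P_\ell)$. There is a set $\Theta_\ell\subset\T$ of at most $m$ points such that every $x\in\cR_\ell$ satisfies $\nt{x+n\w-\theta}<\ve^{a\ell}$ for some $\theta\in\Theta_\ell$ and $|n|\le3\ell$.
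\end{lemma}

\begin{proof}
Otherwise we can choose successively $x_0,\dots,x_m\in\cR_\ell$ with $\nt{x_i-x_j-n\w}\ge\ve^{a\ell}$ for $i\ne j$ and $|n|\le3\ell$. Since $3b\le a$, they form a $(3\ell,\ve^{a\ell})$-nonresonant list $X$. Lemma \ref{glue} gives $|A_{\Lambda_\ell}|_X\le\ve^{2\tau_\ell-ma\ell}\le\ve^{\tau_\ell}$, contrary to $(P_\ell)$.
\end{proof}

\section{Growth away from resonances}

In this section we bound $\|A_J\|$ from below when $J$ contains no resonance of scale $h$. It is essential that the constant $103m$ in the bound does not involve $K$.

\begin{lemma}\label{growth}
Let $h\ge2$ be a power of $2$, and assume $(P_k)$ for all $k<h$. Suppose that $|J|\le4Kh$ and that $x+n\w\notin\cR_h$ for all $n\in J$. Then $\|A_J(x)\|\ge\ve^{103m\ka h}$.
\end{lemma}

\begin{proof}
After a shift, $J$ begins at $h$. Let $J^*=[0,sh)$ be the shortest interval of this form containing $J$. Then $h,2h,\dots,(s-1)h\in J$. By \eqref{mono} we have $\|A_{[0,h)}(x)\|>\ve^{2\ka h}$, so there is a unit vector $w_0$ with $\|A_{[0,h)}(x)w_0\|\ge\ve^{3\ka h}$. Put $w_{n+1}=A(x+n\w)w_n$, and define the loss $d$ on an interval by
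$$\|w_{n'}\|=\ve^{d[n,n')}\|w_n\| .$$
The loss is nonnegative and additive. It suffices to show that $d(J^*)\le103m\ka h$.

Apply \eqref{norms} with $P=A_{[n,n+k)}(x)$, $Q=A_{[n-k,n)}(x)$ and $R=w_{n-k}$. This gives
$$\|A_{\Lambda_k}(x+n\w)\|\le\ve^{d[n,n+k)}+\ve^{2k-d[n-k,n)} .$$
Consider the dyadic intervals $[n,n+k)\subset J^*$, where $k\le h$ is a power of $2$ dividing $n$. Call one \emph{heavy} if its loss exceeds $3\tau_k$. The last inequality shows that
\begin{equation}\label{heavy}
[n,n+k)\text{ heavy},\quad n>0,\quad d[n-k,n)\le k\quad\Longrightarrow\quad x+n\w\in\cR_k .
\end{equation}
The interval $[0,h)$ is not heavy. By \eqref{heavy} and induction from left to right, no interval of length $h$ is heavy.

Suppose that $[n,n+k)$ is heavy, $n>0$ and $x+n\w\notin\cR_k$. Then $d[n-k,n)>k$, so the dyadic parent $[n_1,n_1+2k)$ of $[n-k,n)$ is heavy. Moreover $[n,n+2k)\subset[n_1,n_1+4k)$. Repeating this step, we must stop before reaching length $h$. Hence every heavy interval lies in some $[n,n+2k)$, with $k<h$ dyadic and $n\in J^*$, such that $n=0$ or $x+n\w\in\cR_k$.

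In the second case, Lemma \ref{cover} places $[n,n+2k)$ inside an interval $[n'-3k,n'+5k)$ with $\dist(x+n'\w,\Theta_k)<\ve^{ak}$. These $n'$ lie among $N=5Kh$ consecutive integers. By Lemma \ref{visits}, the number of sites covered by heavy intervals is at most
$$h+8m\bigl(h+8Nb/a+16N\ve^a\bigr)\le17mh .$$
The maximal heavy intervals $I$ are disjoint, and $d(I)\le6\ka|I|$ because the parent of $I$ is not heavy. Every other site has loss at most $3\tau_1=3\ka^2$. Therefore
$$d(J^*)\le102m\ka h+15\ka^2Kh\le103m\ka h .\qedhere$$
\end{proof}

\section{Induction on scales}

We now prove Proposition \ref{key}. At the first scales it follows from the assumption on $V$. At a higher scale, we turn a list violating $(P_\ell)$ into one violating $(P_{\ell'})$ with $\ell'<\ell$.

\begin{lemma}
$(P_\ell)$ holds for $\ell<2K$.
\end{lemma}

\begin{proof}
Suppose that $X$ violates $(P_\ell)$. The upper left entry of $A_{\Lambda_\ell}$ equals $\prod_{|n|\le\ell}v(\cdot+n\w)+O(\ve)$ in $C^m$. By Lemma \ref{factor}, $X$ splits into lists $X_n$, $|n|\le\ell$, with
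$$|v|_{X_n+n\w}\lesssim\ve^{\mu},\qquad\mu=\ka^2(4K)^{-m-1}.$$
The lists $X_n+n\w$ are at distance at least $\ve^{a\ell}$ from each other. By Lemma \ref{glue}, their union $X'$ satisfies $|v|_{X'}\lesssim\ve^{\mu-2Kma}\le\ve^{\mu/2}$. This contradicts Lemma \ref{valent}.
\end{proof}

\begin{lemma}
Let $\ell\ge2K$. If $(P_k)$ holds for all $k<\ell$, then $(P_\ell)$ holds.
\end{lemma}

\begin{proof}
Put $\delta=\ve^{a\ell}$. Suppose that $X$ is a $(3\ell,\delta)$-nonresonant list of $m+1$ points with $|A_{\Lambda_\ell}|_X\le\ve^{\ka\ell}$. Let $h\ge2$ be the power of $2$ with $Kh\le\ell<2Kh$.

\smallskip\noindent\emph{Step 1: grouping the resonant sites.} Let
$$S=\{-\ell,\ell\}\cup\{n\in\Lambda_\ell:\ x+n\w\in\cR_h\text{ for some }x\in X\}.$$
For given $x\in X$ and $\theta\in\Theta_h$, at most one $n'$ with $|n'|\le2\ell$ satisfies $\nt{x+n'\w-\theta}<\ve^{ah}$, because $\ve^{8bKh}>2\ve^{ah}$. By Lemma \ref{cover}, $S$ is a union of at most $p$ sets of diameter at most $6h$.

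Choose a point in each of these sets and put $g=6h$. Whenever two chosen points are within distance $2Dg$, discard one of them and replace $g$ by $3Dg$. We end with points $c_1<\dots<c_k$ of $\Lambda_\ell$, $k\le p$, such that
\begin{equation}\label{groups}
S\subset\bigcup_j(c_j+\Lambda_g),\qquad c_{j+1}-c_j>2Dg,\qquad g\ge h,\qquad2Dg\le\sigma\ell/2 .
\end{equation}
The last inequality follows from $g\le6(3D)^ph$ and the choice of $K$.

\smallskip\noindent\emph{Step 2: passing to a shorter interval.} Put $I_j=c_j+\Lambda_{2g}$ and $J_j=(c_j+g,c_{j+1}-g)$. The chain $I_1,J_1,I_2,\dots,I_k$ covers $\Lambda_\ell$, and consecutive members share $g$ sites. Since $\ka\ell\le h\le g$, Lemma \ref{chain} and \eqref{mono} give
$$|A_{I_1}\otimes A_{J_1}\otimes A_{I_2}\otimes\dots\otimes A_{I_k}|_X\lesssim\ve^{\ka\ell}.$$
By Lemma \ref{factor}, the points of $X$ can be distributed among the factors so that each factor is $O(\ve^{\sigma\ka\ell})$ on its own list.

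On the other hand $J_j\subset\Lambda_\ell\setminus S$, so Lemma \ref{growth} gives
$$\|A_{J_j}(x)\|\ge\ve^{103m\ka h}\ge\ve^{\sigma\ka\ell/2}\qquad\text{for all }x\in X .$$
Thus the factors $A_{J_j}$ receive no points. So $X$ splits into lists $X_1,\dots,X_k$ with $|A_{\Lambda_{2g}}|_{X_j+c_j\w}\lesssim\ve^{\sigma\ka\ell}$.

Let $X'$ be the union of the lists $X_j+c_j\w$. For $i\ne j$ and $|n|\le2Dg$, \eqref{groups} gives $0<|n+c_j-c_i|\le3\ell$. Hence these lists are at distance at least $\delta$ from each other, and $X'$ is $(2Dg,\delta)$-nonresonant. By Lemma \ref{glue},
\begin{equation}\label{short}
|A_{\Lambda_{2g}}|_{X'}\lesssim\delta^{-m}\ve^{\sigma\ka\ell}.
\end{equation}

\smallskip\noindent\emph{Step 3: restoring nonresonance.} At the smaller scale we need $\delta'=\ve^{2ag}$ in place of $\delta$. Write $X'=(x_0,\dots,x_m)$. Let $n_{ij}\in[0,\infty]$ be the least $|n|$ with $\nt{x_i-x_j-n\w}<\delta'$. There are fewer than $(m+1)^2$ pairs $i<j$. So for some $R=2g\Gamma^s$ with $0\le s<(m+1)^2$, no $n_{ij}$ lies in $(R,\Gamma R]$. Put $\ell'=(m+1)R$, and note that
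$$2g+mR\le\ell'\le\Gamma R\le2Dg\le\sigma\ell/2 .$$

Join $i$ to $j$ when $n_{ij}\le R$, and choose a root in each component of this graph. Adding the shifts along a path to the root, we find integers $|t_i|\le mR$ such that $y_i=x_i-t_i\w$ is within $m\delta'$ of the root point. We claim that $Y=(y_0,\dots,y_m)$ is $(3\ell',\delta')$-nonresonant.

Let $0<|n|\le3\ell'$. If $i$ and $j$ are in the same component, then
$$\nt{y_i-y_j-n\w}\ge\ve^{3b\ell'}-2m\delta'\ge\ve^{ag}-2m\delta'\ge\delta' .$$
Otherwise $|n+t_i-t_j|\le3\ell'+2mR=\Gamma R<n_{ij}$, and the same lower bound $\delta'$ holds. This proves the claim. Note that $\delta'\ge\ve^{a\ell'}$.

Split $Y$ into the lists $Y_t=(y_i:t_i=t)$. They are at distance at least $\delta$ from each other, because $X'$ is $(2Dg,\delta)$-nonresonant. Since $t+\Lambda_{2g}\subset\Lambda_{\ell'}$ and $Y_t+t\w\subset X'$, \eqref{mono} gives $|A_{\Lambda_{\ell'}}|_{Y_t}\lesssim|A_{\Lambda_{2g}}|_{X'}$. By Lemma \ref{glue}, \eqref{short} and $2ma\le\sigma\ka/4$,
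$$|A_{\Lambda_{\ell'}}|_Y\le C\delta^{-2m}\ve^{\sigma\ka\ell}\le\ve^{\sigma\ka\ell/2}\le\ve^{\ka\ell'} .$$
This contradicts $(P_{\ell'})$.
\end{proof}

\section{Proof of the main theorem}

\begin{proof}[Proof of Theorem \ref{main}]
If $|E|>\lambda(1+\max|V|)$, then $|\lambda V-E|\ge\lambda$. The three-term recurrence gives $f_{[1,n]}/f_{[1,n-1]}=\lambda V(x+n\w)-E+O(\lambda^{-1})$, and the theorem follows for these $E$.

For the other energies, Proposition \ref{key} and Lemma \ref{cover} give $\mes\cR_n\lesssim n\ve^{an}$. Put $u_n=\int\log\|A_{[0,n)}\|\,dx$, so that $u_n/n\to L+\log\ve$. If $n\ge2$ and $x\notin\cR_n$, then $\|A_I(x)\|>\ve^{2\ka n}$ for all $I\subset[0,n]$. By \eqref{norms},
$$
\frac{\|A_{[0,n]}(x)\|\,\|A_{[1,n-1]}(x)\|}{\|A_{[1,n]}(x)\|\,\|A_{[0,n-1]}(x)\|}=1+O(\ve^{2(n-1)-4\ka n})=1+O(\ve^{n/2}).
$$
On $\cR_n$, the logarithm of this ratio is $O(n|\log\ve|)$ by \eqref{basic}. Integrating, we get $|u_{n+1}-2u_n+u_{n-1}|\lesssim\ve^{an/2}$. Summation over $n\ge2$ gives
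\begin{equation}\label{two}
L+\log\ve=u_2-u_1+O(\ve^{a}).
\end{equation}

By Lemmas \ref{glue} and \ref{valent}, the set $\{|v|<t\}$ cannot contain $m+1$ points at mutual distances at least $Ct^{1/m}$. Hence
\begin{equation}\label{sub}
\mes\{|v|<t\}\lesssim t^{1/m}.
\end{equation}
For $j=1,2$ we have $\|A_{[0,j)}(x)\|=\prod_{i<j}|v(x+i\w)|+O(\ve)$. Where every factor is at least $\ve^{1/4}$, the logarithms of the norm and of the product differ by $O(\ve^{1/2})$. Over the remaining set, both logarithms have integral $O(\ve^{1/(4m)}|\log\ve|)$, by \eqref{basic} and \eqref{sub}. Therefore $u_j=j\int\log|v|+O(\ve^{1/(5m)})$.

Now \eqref{two} yields $L=\int\log|v/\ve|+O(\ve^a)$. This is the asserted formula, with $c=a/2$. Finally, $\int\log|v|\ge-C$ by \eqref{sub}.
\end{proof}

\section{Variations of potential}

This section is independent of the preceding ones. Let $H_n$ be $\lambda^{-1}$ times the Dirichlet matrix of \eqref{eq} on $[1,n]$, with potential $V+W$ and $x=0$. Its normalized eigenvalue counting measures converge weakly to a probability measure $\cN$, supported in a fixed interval $[-C,C]$. The Thouless formula \cite{CS} states that, for every real $E$,
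\begin{equation}\label{thou}
L(\lambda(V+W),\w,E)=\log\lambda+\int\log|s-E/\lambda|\,d\cN(s).
\end{equation}
Shamis and Spencer \cite{ShSp} combined this formula with crude bounds on $\cN$ to treat most energies. To reach all energies we use a second moment bound. Its proof adapts the argument of Combes, Germinet and Klein \cite{CGK} for Minami's estimate.

\begin{lemma}\label{minami}
For every $\ell$ and every open interval $I$,
$$\mathbb P\{\cN(I)>4/T_\ell\}\le(T_\ell|I|/\delta_\ell)^2 .$$
\end{lemma}

\begin{proof}
Drop the index $\ell$. The variable $t_j$ enters $H_n$ through a term $\delta t_jB_j$, where the $B_j\ge0$ are diagonal and $\sum_jB_j=1$. Their ranks $r_j$ satisfy $\sum r_j\le2n$. By equidistribution, $r_j\le3n/T$ for large $n$.

As $t_j$ increases, the eigenvalues $E_k$ of $H_n$ do not decrease, and by interlacing at most $r_j$ of them cross any given level. Thus
\begin{equation}\label{avg}
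\int_{-1}^1\tr\bigl(\delta B_j1_I(H_n)\bigr)\,dt_j=\sum_k\int_{-1}^11_I(E_k)\,\frac{\partial E_k}{\partial t_j}\,dt_j\le r_j|I| .
\end{equation}
Put $\nu=\frac1n\tr1_I(H_n)$. Summing \eqref{avg} over $j$ gives $\mathbb E\nu\le|I|/\delta$.

Let $\nu_j$ be obtained from $\nu$ by replacing $t_j$ with an independent copy. Then $\nu_j$ is independent of $t_j$, and $(\nu-3/T)_+\le\nu_j$ by interlacing. Using \eqref{avg} again,
$$
\mathbb E\bigl[\nu(\nu-3/T)_+\bigr]\le\frac1n\sum_j\mathbb E\bigl[\tr(B_j1_I(H_n))\,\nu_j\bigr]\le(|I|/\delta)^2 .
$$
By Fatou's lemma, the same bound holds with $\cN(I)$ in place of $\nu$. Markov's inequality finishes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{typ}]
Put $\eta_\ell=\theta\delta_\ell^2T_\ell^{-3}$. Apply Lemma \ref{minami} to the $O(1/\eta_\ell)$ intervals $(k\eta_\ell,(k+3)\eta_\ell)$ that meet $[-C,C]$, for every $\ell$. Outside an event of probability $O(\theta\sum_\ell1/T_\ell)=O(\theta)$, we get
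$$\cN\bigl((s_0-\eta_\ell,s_0+\eta_\ell)\bigr)\le4/T_\ell\qquad\text{for all }s_0\text{ and }\ell .$$
By \eqref{scales}, it follows that for every $s_0$
$$
\int\log|s-s_0|\,d\cN(s)\ge\log\eta_1-\sum_\ell\frac4{T_\ell}\log\frac{\eta_\ell}{\eta_{\ell+1}}\ge\log\theta-C .
$$
Apply \eqref{thou}, and replace $\theta$ by a small constant multiple of itself.
\end{proof}

\part{}

\section{Potentials with too few derivatives}

In this section we prove Theorem \ref{rough}; the constants of Part I are no longer in use. We make $m$ simple zeros of the potential merge, by resonance, into one zero of order $m$ of a Dirichlet determinant. Near that zero, a perturbation which is small in $C^r$, $r<m$, can turn the growing solution towards the decaying one. The idea of cancelling the exponent by mixing these two directions is taken from Bochi \cite{Boc} and Wang and You \cite{WY}.

Smooth functions are dense in $\mathcal U_r$. After subtracting a constant, we may therefore start from a smooth $v$ with exactly $m>r$ zeros, all simple. Then $m$ is even and the slopes at the zeros alternate in sign. Forward orbits of the rotation are dense. So, after a translation and a change of variable arbitrarily $C^\infty$-close to the identity, we may assume that the zeros are $n_1\w,\dots,n_m\w$, where
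$$
n_1<\dots<n_m=0,\qquad(-1)^jv'(n_j\w)>0,\qquad k_j\ge m(3mk_{j-1}+1)\quad(j\ge2).
$$
Here $k_1=0$, and $k_j=n_j-n_{j-1}$ for $j\ge2$.

Put $p=2|n_1|$, and fix an integer $N>p$ with $N(m-r)>(m+1)p$. Let $\Lambda=[n_1-M,M]$, where $M/N$ is large in terms of $m$. The product $\Pi(x)=\prod_{n\in\Lambda}v(x+n\w)$ has a zero of order exactly $m$ at $0$. Fix a closed arc $U$ centered at $0$ such that $\Pi^{(m)}\ne0$ on $U$ and the arcs $2U+n\w$, $n\in\Lambda$, are disjoint. Finally put
$$\lambda=1/\ve,\qquad\rho=\ve^N,\qquad I=(-\rho/2,\rho/2),$$
and let $\ve\to0$. Implicit constants are independent of $\ve$. For a potential $\tilde v$, write
$$(H(x)\psi)_n=-\ve\psi_{n+1}-\ve\psi_{n-1}+\tilde v(x+n\w)\psi_n ,$$
and let $H_\Lambda$ be the restriction of $H$ to $\Lambda$.

\begin{lemma}\label{tune}
There are smooth $\tilde v$, converging to $v$ in $C^\infty$ as $\ve\to0$, such that $|\det H_\Lambda|\gtrsim\rho^{m+1}$ on $U$, and such that $g=1/H_\Lambda^{-1}(0,0)$ satisfies
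\begin{equation}\label{gb}
g>0,\qquad|g^{(i)}|\lesssim\ve^{-(m+1)p}\rho^{m-i}\quad(0\le i\le m)\qquad\text{on }I .
\end{equation}
\end{lemma}

\begin{proof}
For $x\in U$, take the Schur complement of $H_\Lambda(x)$ onto the sites $n_1,\dots,n_m$. It is tridiagonal. Write its diagonal entries as $(-1)^jw_j(x)=\tilde v(x+n_j\w)+O(\ve^2)$. Let $b_j(x)$ be the square of its $(j-1,j)$ entry. By Cramer's rule, $\ve^{-2k_j}b_j\asymp1$, with bounded derivatives.

Neither the $b_j$ nor the $O(\ve^2)$ terms involve the potential on the arcs $2U+n_j\w$. Using fixed cutoffs, we may therefore add to each $w_j$ any polynomial of degree at most $m$ with coefficients $o(1)$. First arrange that $w_j(0)=0$; then $w_j'(0)\asymp1$. Up to the signs $(-1)^j$, the pivots of the Schur complement are
$$R_1=w_1,\qquad R_j=w_j+b_j/R_{j-1}.$$

Put $p_j=3mk_j$. We arrange successively, for $j=1,\dots,m$, that
$$R_j=c_jx^j+O(x^{j+1}),\qquad c_j\gtrsim1,$$
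and that the Taylor coefficients of $R_j$ at $0$ up to order $m$ are $O(\ve^{-p_j})$. This holds for $j=1$. Step $j$ will alter only $w_{j-1}$ and $w_j$.

Assume the statement for $j-1$. For small $t>0$ and $i\le m$, the coefficient of $x^i$ in $\Phi=b_j/(t-w_j)$ is
$$b_j(0)\,w_j'(0)^i\,t^{-i-1}(1+O(t)).$$
Choose $t$ so that the coefficient of $x^{j-1}$ equals $c_{j-1}$. Then $t\asymp(\ve^{2k_j}/c_{j-1})^{1/j}\lesssim\ve^{2p_{j-1}+2}$. The lower coefficients of $\Phi$ are $O(c_{j-1}t)=o(1)$. The coefficient of $x^j$ is $\asymp c_{j-1}/t\gg\ve^{-p_{j-1}}$.

Add to $w_{j-1}$ the Taylor polynomial of $\Phi$ of degree $j-2$, and subtract $t$ from $w_j$. Now $\Phi-R_{j-1}$ vanishes to order $j$, with leading coefficient $\asymp c_{j-1}/t$. Hence
$$R_j=\frac{b_j(\Phi-R_{j-1})}{\Phi R_{j-1}}=c_jx^j+O(x^{j+1}),\qquad c_j\asymp t^{1-j}.$$
Also $R_{j-1}(0)=b_j(0)/t\ge\ve^{2k_j}$. So the Taylor coefficients of $R_j$ up to order $m$ are $O(\ve^{-mp_{j-1}-2mk_j})=O(\ve^{-p_j})$. This completes step $j$.

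After step $m$, let $f=\det H_\Lambda$ and $f_0=\det H_{\Lambda\setminus\{0\}}$. Both are bounded in $C^m(U)$. We have $|f_0(0)|\asymp\prod_{j<m}R_j(0)\ge\ve^p$, and $f=f_0R_m$ near $0$. Thus $f$ vanishes to order $m$ at $0$. Since $f^{(m)}=\Pi^{(m)}+o(1)$, we get $|f|\asymp x^m$ and $|f^{(i)}|\lesssim|x|^{m-i}$ on $U$. Moreover $f$ has the sign of $f_0(0)$.

Finally add $\rho^m$ to $w_m$. The determinant becomes $f+\rho^mf_0$, and $g=f/f_0+\rho^m$. For $|x|\le c\ve^p$, with $c$ small, the two terms of the determinant have the same sign and $|f_0|\gtrsim\ve^p$. Elsewhere on $U$ we have $|f|\gtrsim\ve^{mp}\gg\rho^m$. Both assertions follow.
\end{proof}

\begin{lemma}\label{green}
For this $\tilde v$, the inverse $G_x=H(x)^{-1}$ exists on $\ell^2(\Z)$ for every $x$, and
\begin{equation}\label{decay}
|\partial_x^iG_x(j,k)|\lesssim_i\rho^{-(m+1)(i+1)}\ve^{0.9|j-k|}\qquad(i\ge0).
\end{equation}
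Moreover, \eqref{gb} holds for $g(x)=1/G_x(0,0)$.
\end{lemma}

\begin{proof}
By Cramer's rule, $|H_\Lambda^{-1}(j,k)|\lesssim\rho^{-m-1}\ve^{|j-k|}$ on $U$. Define an approximate inverse $P$ column by column. If $k\in n+[n_1,0]$ for some $n$ with $x+n\w\in U$, take column $k$ of $H_{n+\Lambda}(x)^{-1}$, extended by zero. Otherwise $|\tilde v(x+k\w)|\gtrsim1$, and we take the $k$th basis vector divided by $\tilde v(x+k\w)$.

Column $k$ of $HP-1$ has at most two nonzero entries. In the second case they are $O(\ve)$ and lie at $k\pm1$. In the first case they lie at distances $d>M$ from $k$ and are $O(\rho^{-m-1}\ve^d)=O(\ve^{0.99d})$. In the submultiplicative norm
$$\|B\|_*=\sum_{d\in\Z}\ve^{-0.9|d|}\sup_k|B(k+d,k)|$$
we therefore have $\|HP-1\|_*=o(1)$ and $\|P\|_*\lesssim\rho^{-m-1}$. So the self-adjoint operator $H$ is invertible, with $\|G\|_*\lesssim\rho^{-m-1}$. Repeated use of $G'=-GH'G$ gives \eqref{decay}.

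The same bounds hold for $H_\Lambda^{-1}$ on $U$. By the resolvent identity, $G(0,0)-H_\Lambda^{-1}(0,0)=O(\rho^{-C(m)}\ve^M)$ in $C^m(U)$. Since $M/N$ is large, \eqref{gb} persists.
\end{proof}

From now on $g(x)=1/G_x(0,0)$ and $L_1=L(\lambda\tilde v,\w,0)$. Note that $0<L_1\le\log\lambda+O(1)$.

\begin{lemma}\label{close}
Let $0\le\chi\in C_c^\infty(I)$. For $x\in I$ put
$$
z(x)=g(x)\sum_{n\ge1}G_x(-n,0)^2\,(g\chi)(x-n\w),\qquad W=g\Bigl(\frac1{1+z}-\frac1{1+z+\chi}\Bigr),
$$
and extend $W$ by zero. Then $W$ is smooth, and
\begin{equation}\label{exact}
L\bigl(\lambda(\tilde v-W),\w,0\bigr)=\Bigl|L_1-\int_I\log\Bigl(1+\frac\chi{1+z}\Bigr)dx\Bigr| .
\end{equation}
\end{lemma}

\begin{proof}
Smoothness follows from \eqref{decay} and $z\ge0$. Fix $x$, and write $G_x(j,k)=u_js_k$ for $j\le k$. Here $u$ and $s$ solve $H\psi=0$, they decay at $-\infty$ and $+\infty$ respectively, and $\ve(u_{n+1}s_n-u_ns_{n+1})=1$.

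Call $n$ a \emph{visit} if $x+n\w\in I$, and write $g_n,z_n,\chi_n,W_n$ for the values at $x+n\w$. Let $Z_n$ be the sum of $\chi_ku_k/s_k$ over the visits $k<n$. At a visit we have $u_ns_n=1/g_n$, and therefore
$$Z_ns_n=z_nu_n,\qquad Z_{n+1}s_n=(z_n+\chi_n)u_n .$$
Put $\alpha_0=1$. Let $\alpha_{n+1}/\alpha_n=(1+z_n)/(1+z_n+\chi_n)$ at visits, and $\alpha_{n+1}=\alpha_n$ otherwise. Then
$$\psi_n:=\alpha_n(u_n+Z_ns_n)=\alpha_{n+1}(u_n+Z_{n+1}s_n)\qquad\text{for all }n .$$
Hence $(H\psi)_n=0$ away from visits. At a visit,
\begin{align*}
(H\psi)_n&=\ve\bigl[(\alpha_n-\alpha_{n+1})u_{n+1}+(\alpha_nZ_n-\alpha_{n+1}Z_{n+1})s_{n+1}\bigr]\\
&=(\alpha_n-\alpha_{n+1})/s_n=W_n\psi_n .
\end{align*}
So $\psi$ solves the equation with potential $\tilde v-W$.

At visits, the ratios $u_{n-1}/u_n=g_nG_x(n-1,n)$ and $s_{n+1}/s_n=g_nG_x(n,n+1)$ are bounded in $n$. By the equation, so is $s_{n-1}/s_n$. Hence $\|(\psi_n,\psi_{n-1})\|$ is comparable to $\alpha_n\|(u_n,u_{n-1})\|$ along the visits.

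For almost every $x$, Oseledets' theorem shows that $u$ grows at rate $L_1$ as $n\to+\infty$, and Birkhoff's theorem gives the rate of $\alpha_n$. The rate of $\psi$ is thus the number inside the absolute value in \eqref{exact}. By Oseledets' theorem for $\tilde v-W$, it equals $\pm L(\lambda(\tilde v-W),\w,0)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{rough}]
Let $q_n$ be the continued fraction denominators of $\w$, and put $d_n=\nt{q_n\w}$. Recall that $q_nd_{n-1}+q_{n-1}d_n=1$. The ratios $\gamma_n=q_{n-1}d_n/(q_nd_{n-1})$ satisfy $\gamma_n\gamma_{n+1}\le\frac14$. Hence $q_nd_{n-1}\ge\frac23$ for infinitely many $n$. For these $n$, put $q=q_n$ and choose $\ve$ so that $\rho=d_{n-1}$. Then $q\rho\ge\frac23$, and every return time to $I$ is at least $q$.

Fix a smooth $\zeta_0:\R\to[0,1]$ that vanishes on $[-0.49,0.49]$ and equals $1$ outside $[-0.499,0.499]$. Put $\zeta=\zeta_0^{16m}$, so that $|\zeta^{(i)}|\lesssim\zeta^{1-i/(16m)}$ for $i\le m$. For $\ve^{1.6q}\le t\le1$, apply Lemma \ref{close} with
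$$\chi=\frac1\vartheta-1,\qquad\vartheta(x)=t+(1-t)\zeta(x/\rho).$$
For $i\le m$ we have $|\chi^{(i)}|\lesssim\rho^{-i}\vartheta^{-17/16}\le\rho^{-i}\ve^{-1.7q}$. Only terms with $n\ge q$ occur in $z$. So \eqref{decay} gives $\|z\|_{C^m(I)}\lesssim\rho^{-C}\ve^{0.1q}\to0$, uniformly in $t$. Since
$$W=g\Bigl(\frac1{1+z}-\frac\vartheta{1+\vartheta z}\Bigr),$$
\eqref{gb} gives $\|W\|_{C^i}\lesssim\ve^{-(m+1)p}\rho^{m-i}$ for $i\le m$. By interpolation and the choice of $N$, $\|W\|_{C^r}\to0$, uniformly in $t$.

The integral in \eqref{exact} is continuous in $t$ and vanishes at $t=1$. At $t=\ve^{1.6q}$ it is at least
$$0.98\rho\,(1.6q\log\lambda-\log2)\ge1.04\log\lambda>L_1 .$$
So for some $t$ the exponent is zero. This proves the density statement.

By upper semicontinuity, the set of $V\in\mathcal U_r$ such that $L(\lambda V,\w,E)<1/k$ for some $\lambda>k$ and some $E$ is open. We have shown that it is dense. The intersection over $k$ is the required $G_\delta$ set.
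\end{proof}

\section{Liouville frequencies}

In this section we prove Theorem \ref{liou}, by prescribing a solution and reading off the potential. For a positive function $\xi$ put
$$\cF_\w(\xi)(x)=\xi(x)+1/\xi(x-\w).$$
If $\lambda V-E=\cF_\w(\xi)$, then $\varphi(n+1)=\xi(x+n\w)\varphi(n)$ defines a positive solution of \eqref{eq}, and $L=|\int\log\xi|$. A positive solution forces the spectrum to lie in $[E,\infty)$, while $L>0$ off the spectrum. So if $\int\log\xi=0$, then $E$ is the bottom of the spectrum.

\begin{lemma}\label{canard}
Let $\beta(\w)=\infty$, $u\in C^\infty(\T)$ and $k\ge1$. There are smooth $\xi>0$ with $\int\log\xi=0$, and $E\in\R$, for which $\|\cF_\w(\xi)+E-u\|_{C^k}$ is arbitrarily small.
\end{lemma}

\begin{proof}
Take convergents $\alpha=p/q$ such that $\eta=\w-\alpha$ satisfies $q^{-1}\log|\eta|\to-\infty$. By reflection we may assume that $\eta>0$. Write $F=O_*(\eta^j)$ if $\|F\|_{C^i}\le e^{C_iq}\eta^j$ for every $i$, with $C_i$ independent of $q$.

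\smallskip\noindent\emph{Step 1: the periodic problem.} Let $E$ be the minimum over $x$ of the bottom of the spectrum for the periodic potential $u(x+n\alpha)$. After a translation it is attained at $x=0$. Put
$$w=u-E+e^{-q}\sin^2\pi qx .$$
The added term tends to $0$ in $C^\infty$. In this step, $M$ and $f$ refer to the potential $w(x+n\alpha)$ at energy $0$.

All Dirichlet matrices of this problem are positive definite. By the three-term recurrence, $f_{[1,n]}/f_{[1,n-1]}\ge1/\max w$, so $f_{[1,q-1]}\ge e^{-Cq}$. Let $\Delta=\tr M_{[1,q]}$. Then $\Delta-2$ is the product of the $q$ periodic eigenvalues. The lowest is at least $e^{-q}\sin^2\pi qx$. By interlacing, the product of the others is at least $f_{[1,q-1]}$. Thus
$$\Delta-2\ge e^{-Cq}\sin^2\pi qx,\qquad\Delta=2\ \text{ on }\Z/q .$$
It follows that $\sqrt{\Delta^2-4}=|\sin\pi qx|\,h(x)$, with $h$ smooth and $h,1/h=O_*(1)$.

Write $\Delta=2\cosh\gamma$. Then $\gamma$ has period $1/q$, and $e^{-Cq}|\sin\pi qx|\le\gamma\le Cq$. The eigenvectors $(\xi_\pm,1)$ of $M_{[1,q]}$ are given by
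$$\xi_\pm=\frac{e^{\pm\gamma}+f_{[2,q-1]}}{f_{[1,q-1]}}>0 ,$$
and they satisfy
\begin{equation}\label{floq}
\cF_\alpha(\xi_\pm)=w,\qquad\sum_{j=0}^{q-1}\log\xi_\pm(x+j\alpha)=\pm\gamma(x).
\end{equation}
In particular $\xi_\pm\asymp1$. Let $\xi_0$ equal $\xi_+$ just to the left of each point of $\Z/q$, and $\xi_-$ just to the right. By the formula for the square root, $\xi_0$ is smooth and $O_*(1)$ within distance $1/(3q)$ of $\Z/q$. It also solves $\cF_\alpha(\xi_0)=w$. It remains to pass from $\xi_-$ back to $\xi_+$ between consecutive points of $\Z/q$.

\smallskip\noindent\emph{Step 2: approximate solutions for $\w$.} Let $y\in[0,1/q)$ denote $x$ modulo $1/q$. Choose $d=e^{-C'q}$ with $qd=o(\int_0^{1/q}\gamma)$. We claim that on $B=\{\dist(x,\Z/q)\ge d/2\}$ there are functions
$$\hat\xi_\pm=\xi_\pm+O_*(\eta),\qquad\Phi=\frac2{q\eta}\int_0^y\gamma+O_*(1)$$
such that
\begin{equation}\label{approx}
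\cF_\w(\hat\xi_\pm)=w+O_*(\eta^{k+1}),\qquad\Phi(\cdot+\w)-\Phi=\log(\hat\xi_+/\hat\xi_-)+O_*(\eta^{k+1}).
\end{equation}
We start on $\{\dist(x,\Z/q)\ge d/4\}$ and make finitely many corrections, each of which shrinks the domain by $\eta\ll d$.

The linearization of $\cF_\alpha$ at $\xi_\pm$ is $\zeta\mapsto\zeta-(\zeta/\xi_\pm^2)(\cdot-\alpha)$. On each $\alpha$-orbit this is a cyclic system with determinant $1-e^{\mp2\gamma}$. So its inverse has entries $O_*(1)$ on our domain. An error $O_*(\eta^j)$, $j\ge1$, in the first equation is therefore reduced to $O_*(\eta^{j+1})$ by a correction $O_*(\eta^j)$.

For the second equation, write a right side $F=O_*(\eta^j)$ as $\bar F+F_1(\cdot+\alpha)-F_1$. Here $\bar F$ is the average over $\alpha$-orbits, and $F_1=O_*(\eta^j)$. Then $F_1+\eta^{-1}\int^y\bar F$ solves the equation up to $O_*(\eta^{j+1})$. By \eqref{floq}, the first average is $2\gamma/q+O_*(\eta)$. Iteration proves the claim.

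\smallskip\noindent\emph{Step 3: gluing.} For $y_0\in[4d,1/q-4d]$, define on $B$
$$z=\exp\Bigl(\Phi-\frac2{q\eta}\int_0^{y_0}\gamma\Bigr),\qquad\hat\xi=\frac{\hat\xi_-+z\hat\xi_+}{1+z}.$$
With $z_1=z\hat\xi_+/\hat\xi_-$ we have the identity
$$\frac1{\hat\xi}=\frac{1/\hat\xi_-+z_1/\hat\xi_+}{1+z_1}.$$
By \eqref{approx}, $\log z_1(\cdot-\w)=\log z+O_*(\eta^{k+1})$. All derivatives of $s\mapsto e^s/(1+e^s)$ are bounded, and $\log z=O_*(\eta^{-1})$. Therefore $\cF_\w(\hat\xi)-w$ has $C^k$ norm at most $e^{Cq}\eta$.

If $|y-y_0|\ge d$, then $|\log z|\ge e^{-Cq}/\eta$. Hence $\hat\xi=\xi_-+O_*(\eta)$ for $y\le y_0-d$, and $\hat\xi=\xi_++O_*(\eta)$ for $y\ge y_0+d$. Let $\xi=\xi_0$ within distance $d$ of $\Z/q$, let $\xi=\hat\xi$ beyond distance $2d$, and interpolate with a cutoff in between. Within distance $3d$ we have $\xi=\xi_0+O_*(\eta)$. So $\|\cF_\w(\xi)-w\|_{C^k(\T)}\le e^{Cq}\eta\to0$, uniformly in $y_0$.

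Finally, by \eqref{floq},
$$\int_\T\log\xi=-\int_0^{y_0}\gamma+\int_{y_0}^{1/q}\gamma+O(qd).$$
The left side is continuous in $y_0$ and has opposite signs at the two ends of the range. So it vanishes for some $y_0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{liou}]
Fix $\lambda$. The bottom of the spectrum depends continuously on $V$, so the exponent at that energy is upper semicontinuous in $V$. By Lemma \ref{canard} it vanishes on a dense subset of $C^\infty(\T)$. Its zero set is therefore a dense $G_\delta$. Intersect over rational $\lambda>0$.
\end{proof}

\appendix

\section{Divided differences}

Put $e(x)=e^{2\pi ix}$. For a vector-valued function $F$ on $\T$ let
$$D_yF(x)=\frac{F(x)-F(y)}{e(x)-e(y)} .$$
Near $y$, the numerator is $(x-y)\int_0^1F'(y+t(x-y))\,dt$. So $D_y$ maps $C^j$ boundedly to $C^{j-1}$, and $D_yF$ depends continuously on $y$. For $F\in C^j$ and $Y=(y_0,\dots,y_j)$, the divided difference $F[Y]=D_{y_1}\cdots D_{y_j}F(y_0)$ is thus continuous in $Y$. It is also symmetric in $Y$.

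For a list $X$ with $|X|\le m+1$ and $F\in C^{|X|-1}$, put
$$|F|_X=\max_{\emptyset\ne Y\subset X}\|F[Y]\|,\qquad|F|_\emptyset=0 .$$
The definition and the Leibniz rule give
\begin{equation}\label{leib}
|F|_X\lesssim\|F\|_{C^m},\qquad|F(\cdot+t)|_X=|F|_{X+t},\qquad|FG|_X\lesssim|F|_X|G|_X ,
\end{equation}
for matrix products and for tensor products.

\begin{lemma}\label{glue}
Suppose that $X$ is split into lists $X_i$ at distance at least $\delta$ from each other, where $\delta\le1$. Then $|F|_X\le\delta^{-m}\max_i|F|_{X_i}$.
\end{lemma}

\begin{proof}
If $Y\subset X$ contains points $y,y'$ from different parts, use
$$F[Y]=\frac{F[Y\setminus y]-F[Y\setminus y']}{e(y')-e(y)},\qquad|e(y')-e(y)|\ge4\delta .$$
After at most $m$ rounds, each remaining list lies in a single part.
\end{proof}

The next lemma says that an approximate zero of a product belongs to one of the factors. It plays the role of Eliasson's transversality estimate for products \cite{El}.

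\begin{lemma}\label{factor}
Suppose that $|F_i|_X\le M$ for $1\le i\le k$, and that $|F_1\otimes\dots\otimes F_k|_X\le\eta$. Then $X$ splits into lists $X_1,\dots,X_k$, possibly empty, such that
$$|F_i|_{X_i}\le C(m,k,M)\,\eta^{k^{-|X|}} .$$
\end{lemma}

\begin{proof}
We may assume that $\eta\le1$, and we use induction on $|X|$. Take $y\in X$. One factor, say the first, has $\|F_1(y)\|\le\eta^{1/k}$. This settles the case $|X|=1$. In general, with $G=F_2\otimes\dots\otimes F_k$,
$$D_y(F_1\otimes G)=D_yF_1\otimes G+F_1(y)\otimes D_yG .$$
Hence $|D_yF_1\otimes G|_{X\setminus y}\lesssim\eta^{1/k}$. Apply the inductive hypothesis to $D_yF_1,F_2,\dots,F_k$ on $X\setminus y$, and add $y$ to the first list. The divided differences of $F_1$ that involve $y$ then have the required size. So do the others, by \eqref{leib} and the identity $F_1=F_1(y)+(e-e(y))D_yF_1$.
\end{proof}

\begin{lemma}\label{valent}
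If $V$ is $m$-valent, then $|V-s|_X\ge c(V)>0$ for all $s\in\R$ and all lists $X$ of $m+1$ points.
\end{lemma}

\begin{proof}
The quantity is continuous in $(s,X)$ and tends to infinity with $|s|$. If it vanished, then each point occurring $j$ times in $X$ would be a zero of $V-s$ of multiplicity at least $j$. This would give $m+1$ zeros.
\end{proof}

\section{Products of $2\times2$ matrices}

The following identity takes the place of the avalanche principle of Goldstein and Schlag \cite{GS1}. Let $P,Q$ be $2\times2$ matrices, and let $R$ have two rows. Expanding the products gives
\begin{equation}\label{ident}
(PQ)_{ik}(QR)_{jl}-(PQR)_{il}Q_{jk}=\pm P_{i,3-j}R_{3-k,l}\det Q .
\end{equation}
Taking Euclidean norms over the four indices, we obtain
\begin{equation}\label{norms}
\bigl|\,\|PQ\|\,\|QR\|-\|PQR\|\,\|Q\|\,\bigr|\le\|P\|\,\|R\|\,|\det Q| .
\end{equation}

\begin{lemma}\label{chain}
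Let $I_1,\dots,I_k$ be intervals whose left and right endpoints both increase strictly. Suppose that consecutive intervals share at least $g\ge1$ sites, and let $I$ be their union. Then, in the notation of Section 2,
$$|A_{I_1}\otimes\dots\otimes A_{I_k}|_X\le C(m,k)\bigl(|A_I|_X+\ve^{2g}\bigr).$$
\end{lemma}

\begin{proof}
Apply \eqref{ident} with $P=A_{I_2\setminus I_1}$, $Q=A_{I_1\cap I_2}$ and $R=A_{I_1\setminus I_2}$. By \eqref{basic} and \eqref{leib}, whenever $|F|_X\lesssim1$ we have
$$|A_{I_1}\otimes A_{I_2}\otimes F|_X\lesssim|A_{I_1\cup I_2}\otimes F|_X+\ve^{2g}.$$
Repeat with $I_1\cup I_2$ and $I_3$, and so on.
\end{proof}

\section{Returns of the rotation}

Let $\nu(N,\delta)$ be the largest number of points $x+n\w$, $0\le n<N$, that can lie in an arc of length $\delta$.

\begin{lemma}\label{visits}
In the notation of Section 2, with $k$ running over the powers of $2$ smaller than a given power $h$ of $2$,
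$$\sum_{k<h}k\,\nu(N,2\ve^{ak})\le h+8Nb/a+16N\ve^a .$$
\end{lemma}

\begin{proof}
Let $q$ be the largest continued fraction denominator of $\w$ with $q\le N$. For $0<n<N$ we have $\nt{n\w}\ge\nt{q\w}\ge\ve^{bq}$. So $\nu(N,2\ve^{ak})\le1$ when $k>2bq/a$, and these $k$ contribute at most $h$.

Any $q$ consecutive points of an orbit are at mutual distances at least $1/(2q)$. Hence $\nu(N,\delta)\le(2N/q)(1+2q\delta)$. The terms with $k\le2bq/a$ therefore contribute at most
$$\frac{4bq}a\cdot\frac{2N}q+8N\sum_{k\ge1}k\ve^{ak}\le\frac{8Nb}a+16N\ve^a .\qedhere$$
\end{proof}

\end{document}
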